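\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\les}{\lesssim}
\newcommand{\ja}[1]{\langle #1\rangle}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cO}{\mathcal O}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Generic scattering for the mass-subcritical NLS]{Generic scattering in $L^2$ for the mass-subcritical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation on $\R^d$, $d\geq1$, with a power $1+\frac2d<p<1+\frac4d$, for data which are only assumed to have finite mass. We show that every solution has a scattering state in the weak sense, and approaches it at a polynomial rate which is uniform on bounded subsets of $L^2$. It follows that the data which scatter strongly form a dense $G_\delta$ subset of $L^2$, that they are exactly the Lyapunov stable ones, and that every element of $L^2$ is the scattering state of such a solution. On the line we also prove that every solution of finite mass tends to zero locally, which answers, for $3<p<5$, a question of Burq and Thomann.
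\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{General introduction}
Let $d\geq1$ and assume throughout that
\begin{equation}\label{range}
1+\frac2d<p<1+\frac4d .
\end{equation}
This article is about the asymptotic behaviour of the solutions to
\begin{equation*}\tag{$NLS_p$}\label{NLS}
\left\{\begin{aligned}
&i\partial_sU+\Delta U=|U|^{p-1}U,\quad (s,y)\in\R\times\R^d,\\
&U|_{s=0}=U_0,
\end{aligned}\right.
\end{equation*}
when nothing is known about $U_0$ except that it belongs to $L^2(\R^d)$. The equation defines a continuous global flow $\Psi(s)$ on $L^2$, on $H^1$ and on $\Sigma=\{U\in H^1:|y|U\in L^2\}$, see \cite{Tsutsumi,Cazenave}.

At both ends of \eqref{range} the question of scattering is settled. For $p\leq1+\frac2d$ nontrivial solutions are not asymptotically free \cite{Barab,Cazenave}, and for $p=1+\frac4d$ all solutions of finite mass are \cite{Dodson}. In between, the mass is supercritical for the long time problem: the scaling
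\begin{equation}\label{scaling}
U\longmapsto\lambda^{\frac2{p-1}}U(\lambda^2s,\lambda y)
\end{equation}
makes any solution small in $L^2$, so that smallness is of no help. The known scattering results for large data use either spatial decay of $U_0$ or, following Burq and Thomann \cite{BT}, a random choice of $U_0$.

We use neither. We first prove an asymptotic statement which holds for {\em all} data in $L^2$, with a rate depending only on the mass. We then use this uniformity to show that a {\em generic} solution scatters, and to solve the final state problem in $L^2$. The one-dimensional case, which is the setting of \cite{BT}, is by far the most delicate.

\subsection{Weak scattering for all data}

\begin{thm}\label{thm1}
There exists $\delta=\delta(d,p)>0$ with the following property. For every $U_0\in L^2(\R^d)$, the function $e^{-is\Delta}\Psi(s)U_0$ has a weak limit $\fS^\pm U_0$ in $L^2$ when $s\to\pm\infty$. Moreover, for all $M>0$ and $\chi\in C_0^\infty(\R^d)$ there exists $C>0$ such that
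\begin{equation}\label{rate}
\sup_{\|U_0\|_{L^2}\leq M}\big\|\chi(D)\big(e^{-is\Delta}\Psi(s)U_0-\fS^\pm U_0\big)\big\|_{L^\infty(\R^d)}\leq C\ja{s}^{-\delta},\qquad \pm s\geq0 .
\end{equation}
\end{thm}

For $d\geq3$ this is a classical consequence of the dispersive estimate (see {\it e.g.} \cite{Nakanishi}), and the new cases are $d=1,2$. If $d\leq2$, testing the nonlinearity against a free wave on $[T,2T]$ gives the bound $T^{-d/2}\int_T^{2T}\!\int|U|^p\les T^{1-d/2}$. This just fails to decay for $d=2$, and grows like $T^{1/2}$ for $d=1$. We shall recover this loss by removing from the test function a small set of velocities, chosen according to the solution.

\subsection{Scattering results}
For $X=L^2(\R^d)$ or $X=H^1(\R^d)$, we set
$$\mathbf S^\pm(X)=\Big\{U_0\in X:\ \lim_{s\to\pm\infty}\big\|\Psi(s)U_0-e^{is\Delta}\fS^\pm U_0\big\|_X=0\Big\}.$$

\begin{thm}\label{thm2}
Let $X=L^2(\R^d)$ or $X=H^1(\R^d)$.
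\begin{enumerate}[$(i)$]
\item The set $\mathbf S^+(X)\cap\mathbf S^-(X)$ is a dense $G_\delta$ subset of $X$.
\item An element $U_0\in X$ belongs to $\mathbf S^\pm(X)$ if and only if it is Lyapunov stable, that is
$$\sup_{\pm s\geq0}\|\Psi(s)V_0-\Psi(s)U_0\|_X\longrightarrow0\quad\text{when }V_0\longrightarrow U_0\text{ in }X.$$
\item The maps $\fS^\pm:\mathbf S^\pm(X)\to X$ are continuous and onto. Thus every free wave with data in $X$ is asymptotic in $X$ to a solution of \eqref{NLS}.
\end{enumerate}
\end{thm}

For $U_0\in\Sigma$, scattering in $L^2$ is due to Tsutsumi and Yajima \cite{TY}, and scattering in $H^1$ to Burq, Georgiev, Tzvetkov and Visciglia \cite{BGTV}. In our notation, in the whole range \eqref{range},
\begin{equation}\label{known}
\Sigma\subset\mathbf S^\pm(H^1)\subset\mathbf S^\pm(L^2),
\end{equation}
and this is where the density in $(i)$ comes from. Shen and Wu \cite{SW} lowered the weight to $\ja{y}^{\sigma}$ for some $\sigma<1$. All weighted spaces are meagre in $L^2$, so these results give no information on generic data. Without weights, almost sure scattering was obtained in \cite{BT} for $d=1$, by Latocca \cite{Latocca} for radial data, and in \cite{SW} for a randomisation on shrinking cubes. Theorem~\ref{thm2} is a topological counterpart of these results and does not contain them (the data in \cite{BT} have infinite mass). The continuity in $(iii)$ may be compared with the limitations on the regularity of the scattering maps found by Lee \cite{Lee}.

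The surjectivity in $(iii)$ was proved by Nakanishi \cite{Nakanishi} for $d\geq3$, and by Holmer and Tzirakis \cite{HT} for $d=2$ and $X=H^1$. We use Nakanishi's compactness argument. To our knowledge the cases $d=1$, and $d=2$ with $X=L^2$, were open; see \cite{Murphy,NY} for random final states.

\begin{rem}
We do not prove that $\mathbf S^\pm(X)=X$. Whether some exceptional solution fails to scatter remains an open problem.
\end{rem}

\subsection{Local decay and invariant measures}
In \cite[Remark 3.4]{BT} it is asked whether, for $d=1$ and $1<p<5$, all solutions with data in $L^2$ tend to zero locally in space. This holds for $H^1$ data by a result of Visciglia \cite{Visciglia}, and for $p=3$ Ifrim and Tataru \cite{IT} proved a global $L^6$ bound for $L^2$ data. We give a positive answer in the range \eqref{range}.

\begin{thm}\label{thm3}
Let $d=1$ and $3<p<5$. For every $U_0\in L^2(\R)$,
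$$\sup_{a\in\R}\|\Psi(s)U_0\|_{L^2(a,a+1)}\longrightarrow0,\qquad s\longrightarrow\pm\infty .$$
In particular $\delta_0$ is the only Borel probability measure on $L^2(\R)$ which is invariant under $\Psi$.
\end{thm}

\subsection{Plan of the paper}
Section~\ref{sec2} reduces Theorem~\ref{thm1} to an estimate on a finite time interval, and proves it for $d\geq3$. The case $d=2$ is treated in Section~\ref{sec3}. The next three sections concern $d=1$. They rest on the interaction Morawetz identity of \cite{CGT,PV}, which we apply to frequency truncations of the solution and to their translates, an idea taken from \cite{IT}. In that work the truncation errors are removed by multilinear normal forms, which are not available for our nonlinearity. In Section~\ref{sec4} we show that these errors are controlled by the Morawetz density itself, because this density measures the local distance to plane waves. In Section~\ref{sec5} we derive the Morawetz estimates and Theorem~\ref{thm3}. In Section~\ref{sec6} a stopping time argument, in the spirit of the Calder\'on--Zygmund decomposition, propagates the estimates to low frequencies outside a small set. Theorem~\ref{thm2} is proved in Section~\ref{sec7}. An appendix recalls why the flow is weakly continuous.

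\subsection{Notations}
We set $F(z)=|z|^{p-1}z$ and $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)dx$. The notation $A\les B$ means $A\leq CB$, where $C$ depends only on $d$, $p$ and on fixed test functions. We fix a radial $m\in C_0^\infty(\{|\xi|<2\})$ with $0\leq m\leq1$ and $m=1$ on $\{|\xi|\leq1\}$, and we write
$$P_K=m(D/K),\qquad u_K=P_Ku.$$
Thus $P_KP_L=P_K$ if $L\geq2K$. By time reversal, it is enough to consider $s\to+\infty$.

\section{Reduction to a finite time interval}\label{sec2}

\subsection{The main estimate}
Until the end of Section~\ref{sec6}, $I=[0,T']$ is a compact interval, $\fa\in C(I;[1,2])$, and $u\in C(I;H^1(\R^d))$ is a solution of
\begin{equation}\label{eq}
i\partial_tu+\Delta u=\fa(t)F(u),\qquad \|u(t)\|_{L^2}\leq1 .
\end{equation}
No constant will depend on $I$, $\fa$ or $u$. By the local theory in $L^2$, for every interval $J\subset I$ with $|J|\leq1$,
\begin{equation}\label{stri}
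\|u\|_{L^q(J;L^r)}\les1\quad\text{if }\ \frac2q+\frac dr=\frac d2,\ q>2 .
\end{equation}
In particular $\|u\|_{L^r(J\times\R^d)}\les1$ for $2\leq r\leq2+\frac4d$.

\begin{prop}\label{main}
There exists $\delta\in(0,1]$, depending only on $d$ and $p$, such that for all $\psi\in C_0^\infty(\R^d)$ and all $T\geq\max(1,T')$, setting $\psi_T=T^{-d/2}\psi(\cdot/T)$,
$$\Big|\int\big(u(T')-u(0)\big)\psi_T\,dx\Big|\leq C_\psi T^{-\delta}.$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By \eqref{scaling} we may take $M=1$. Assume first that $U_0\in\Sigma$, and let $U(s)=\Psi(s)U_0$. For $T\geq1$ we define $u$ by the pseudo-conformal transform
$$U(s,y)=\Big(\frac Ts\Big)^{d/2}e^{\frac{i|y|^2}{4s}}\,u\Big(T-\frac{T^2}s,\frac{Ty}s\Big),\qquad T\leq s\leq2T.$$
Then $u$ solves \eqref{eq} on $[0,T/2]$, with $\fa=(s/T)^{2-d(p-1)/2}\in[1,2]$. Let $\widehat\varphi\in C_0^\infty$. Up to an error $O(1/s)$ in $L^2$, we have $e^{is\Delta}\varphi=(4\pi is)^{-d/2}e^{i|y|^2/4s}\widehat\varphi(y/2s)$. Hence
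$$\big(e^{-is\Delta}U(s),\varphi\big)_{L^2}=\int u\Big(T-\frac{T^2}s,x\Big)\psi_T(x)\,dx+O(T^{-1}),$$
where $\psi$ is the complex conjugate of $(4\pi i)^{-d/2}\widehat\varphi(\cdot/2)$. By Proposition~\ref{main}, the left-hand side varies by $O(T^{-\delta})$ on $[T,2T]$. This bound extends to $U_0\in L^2$ by continuity of the flow. Summing over dyadic intervals gives the weak limit, with the rate $s^{-\delta}$ against $\varphi$. By translation invariance the same bound holds against all translates of $\varphi$, which is \eqref{rate}.
\end{proof}

\subsection{Removing a small set}
Let $1\leq R\leq T$ and let $\zeta$ be a smooth function with $0\leq\zeta\leq1$ and $|\nabla^k\zeta|\leq C_kR^{-k}$. Set $\phi=\zeta\psi_T$. Since $\|\Delta\phi\|_{L^2}\les R^{-2}$, testing \eqref{eq} against $\phi$ gives
\begin{multline}\label{cut}
\Big|\int\big(u(T')-u(0)\big)\psi_T\,dx\Big|\les T^{-d/2}\big|\supp\psi_T\cap\{\zeta\neq1\}\big|^{1/2}\\
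+TR^{-2}+\int_I\Big|\int F(u)\phi\,dx\Big|dt .
\end{multline}
Let $|J|\leq1$. By \eqref{stri} if $p>2$, and by the H\"older inequality if $p\leq2$,
\begin{equation}\label{trivial}
\int_J\int|F(u)\phi|\les\begin{cases}T^{-d/2}&\text{if }p>2,\\ T^{-d(p-1)/2}&\text{if }p\leq2.\end{cases}
\end{equation}
With $\zeta=1$ and $R=T$, this proves Proposition~\ref{main} for $d\geq3$. For $d\leq2$ it shows that we may assume that $T'$ is an integer. We may also assume that $T$ is large.

\section{The two-dimensional case}\label{sec3}

Here $d=2$ and $2<p<3$, and we set $V=|u|^{p-1}$. We use Tao's bilinear restriction theorem \cite{Tao}: if $\widehat f$ and $\widehat g$ are supported in squares whose sides and mutual distance are comparable to $N$, then for $q>5/3$
\begin{equation}\label{tao}
\|e^{it\Delta}f\;e^{it\Delta}g\|_{L^q(\R\times\R^2)}\leq C_qN^{2-\frac4q}\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}

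\begin{lem}\label{lemV}
There exists $\gamma\in(0,1)$ such that, for $|J|\leq1$ and $h\in\R^2$,
$$\|V(t,x+h)-V(t,x)\|_{L^2(J\times\R^2)}\les|h|^\gamma.$$
\end{lem}

\begin{proof}
Split the frequency space into squares of side $N/10$. By \eqref{tao} and the Cauchy--Schwarz inequality, for all $f,g\in L^2$,
$$\big\|(P_{2N}-P_N)\big(e^{it\Delta}f\,\ov{e^{it\Delta}g}\big)\big\|_{L^{7/4}}\les N^{-2/7}\|f\|_{L^2}\|g\|_{L^2}.$$
By \eqref{stri} we have $\|F(u)\|_{L^1(J;L^2)}\les1$, so the Duhamel formula gives $\|(P_{2N}-P_N)|u|^2\|_{L^{7/4}(J\times\R^2)}\les N^{-2/7}$. Therefore the function $D_h=|u|^2(\cdot+h)-|u|^2$ is $O(|h|^{2/7})$ in $L^{7/4}(J\times\R^2)$. It is bounded in $L^1$ and in $L^2$, hence its $L^{p-1}$ norm is bounded by a positive power of $|h|$. We conclude with $|V(\cdot+h)-V|\leq|D_h|^{(p-1)/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main} for $d=2$]
Let $\eps=\gamma/100$ and
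$$N=T^\eps,\qquad K=T^{1/4},\qquad R=T^{\frac12+\eps},\qquad S=T^{\gamma/8}.$$
Let $E$ be the set of $x$ such that $|u_{8N}(t,x)|>1/N$ for some $t\in I$.

\underline{Step 1: the set $E$ is small.} Let $\theta=m((\cdot-x_0)/R)$. Then
$$\frac d{dt}\int\theta|u_K|^2=2\int\nabla\theta\cdot\Im(\ov{u_K}\nabla u_K)+2\fa\,\Im\int\theta\,\ov{u_K}\,[P_K,V]u .$$
By Lemma~\ref{lemV}, $\|[P_K,V]u\|_{L^{4/3}(J\times\R^2)}\les K^{-\gamma}$ when $|J|\leq1$. Thus, on a time interval of length $S$, the variation of $\int\theta|u_K|^2$ is
$$\les S(K/R+K^{-\gamma})\les T^{-\gamma/8}\ll N^{-4}.$$
If $|u_{8N}(t,x_0)|>1/N$, then $\int\theta|u_K(t)|^2\gtrsim N^{-4}$, because $u_{8N}=P_{8N}u_K$. So there exists $t'\in S\mathbb Z\cap I$ such that $u_K(t')$ has mass $\gtrsim N^{-4}$ in the ball $B(x_0,2R)$. Consequently $E$ is covered by $O(N^4T/S)$ balls of radius $4R$. We can therefore choose $\zeta$ in \eqref{cut} which vanishes on $E$, with
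$$|\{\zeta\neq1\}|\les N^4TR^2/S\leq T^{2-\eps}.$$

\underline{Step 2: the nonlinear term.} Let $|J|\leq1$ and write
$$F(u)=(V-P_NV)u+(P_NV)u_{8N}+(P_NV)(u-u_{8N}).$$
The first term is $O(N^{-\gamma})$ in $L^1(J\times\R^2)$ by Lemma~\ref{lemV}. At each time, the norm of the second one in $L^1(\R^2\setminus E)$ is at most
$$\|P_NV\|_{L^{2/(p-1)}}\|u_{8N}\|_{L^{2/(3-p)}(\R^2\setminus E)}\les N^{2-p}.$$
The third one is bounded in $L^1(J\times\R^2)$ and has spectrum in $\{|\xi|\geq6N\}$, while $\|(1-P_N)\phi\|_{L^\infty}\les(TNR)^{-1}$. Since $\|\phi\|_{L^\infty}\les T^{-1}$, the last term in \eqref{cut} is $\les N^{-\gamma}+N^{2-p}$, and the result follows.
\end{proof}

\section{Nonlinear estimates on the line}\label{sec4}

In Sections~\ref{sec4}--\ref{sec6} we have $d=1$ and
$$\kappa=p-3\in(0,2).$$
The letters $K,L,r$ denote elements of $2^{\mathbb Z}$, and we fix an integer $n\geq200/\kappa$. In the present section $J\subset I$ is an interval and the time $t\in J$ is fixed.

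\subsection{The distance to plane waves}
For a function $z$ on $\R$ we set
$$B[z](x,y)=z'(x)\ov{z(y)}+z(x)\ov{z'(y)}=(\partial_x+\partial_y)\big(z(x)\ov{z(y)}\big).$$
This expression vanishes on plane waves, and $B[z](x,x)=(|z|^2)'(x)$. To the frequency $K$ we associate $z=u_{64K}$ and
\begin{gather*}
\beta_K(x,y)=\frac1K\sup_{a,b\in\R}\frac{|B[z](x+a,y+b)|}{\ja{Ka}^n\ja{Kb}^n},\qquad \beta_K(x)=\beta_K(x,x),\\
\alpha_K(x)=\big(|z(x)|^2+\beta_K(x)\big)^{1/2},\qquad \xi_K=\frac1K\Im\frac{z'}z,\qquad \Lambda_K=\big(K^{1/2}\|z\|_{L^\infty(J\times\R)}\big)^{\kappa/2},
\end{gather*}
with $\xi_K=0$ where $z=0$. Directly from the definitions, $\alpha_K$ and $\beta_K$ vary slowly at the scale $1/K$:
\begin{equation}\label{slow}
\beta_K(x+a,y+b)\les\ja{Ka}^n\ja{Kb}^n\beta_K(x,y),\qquad \alpha_K(x+a)\les\ja{Ka}^{n+1}\alpha_K(x).
\end{equation}
In particular $|\partial_x^ju_K|\les K^j\alpha_K$ for $j\leq2$. Let $\omega_K(a)=K\ja{Ka}^{-2n}$. The functions $z$ and $B[z]$ are reproduced by convolution with Schwartz kernels at the scale $1/K$, so the Cauchy--Schwarz inequality gives
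\begin{equation}\label{peetre}
\beta_K(x,y)^2\les\frac1{K^2}\iint\omega_K(a)\omega_K(b)\,|B[z](x+a,y+b)|^2dadb,\qquad \alpha_K^2\les\omega_K*|z|^2 .
\end{equation}
Hence $\|\alpha_K\|_{L^q}\les\|z\|_{L^q}$ for $q\geq2$, and by the Bernstein inequality
\begin{equation}\label{Lambda}
\alpha_K^\kappa\les\Lambda_K\les K^{\kappa/2}.
\end{equation}
Finally, if $Q$ is an interval with $|Q|\geq1/K$ and $\int_Q\alpha_K^2\leq\mu$, then
\begin{equation}\label{GN}
\sup_Q\alpha_K^2\les K\mu,\qquad \int_Q\alpha_K^8\les K^2\mu^2\int_Q\beta_K(x)^2dx+\mu^4|Q|^{-3}.
\end{equation}
The first bound comes from \eqref{slow}. The second one follows from the first and from the inequality $\|f\|_{L^4}^4\les\|f\|_{L^1}^2\|f'\|_{L^2}^2+\|f\|_{L^1}^4|Q|^{-3}$ on $Q$, applied to $f=|z|^2$.

\begin{lem}\label{plane}
For all $x,a,b\in\R$,
$$\big|z(x+a)\ov{z(x+b)}-|z(x)|^2e^{iK\xi_K(x)(a-b)}\big|\les\big(\ja{Ka}\ja{Kb}\big)^{2n+1}\beta_K(x).$$
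\end{lem}

\begin{proof}
We may assume $K=1$ and $x=0$. Let $\rho=|z|^2$, $\ell=|a|+|b|$, and let $D\leq\ja{\ell}^{2n}\beta_1(0)$ be the maximum of $|B[z]|$ on $[-\ell,\ell]^2$. We show that the left-hand side is $O(\ell D)$. On $[-\ell,\ell]$ we have $|\rho-\rho(0)|\leq\ell D$, so this is clear if $\rho(0)\leq\ell D$. Otherwise $\rho\leq2\rho(0)$ on $[-\ell,\ell]$, and on this interval the function $f(c)=z(c)\ov{z(0)}$ satisfies
$$f'(c)-i\xi_1(0)f(c)=B[z](c,0)-\frac{\rho'(0)}{2\rho(0)}f(c)=O(D).$$
Thus $f(a-b)=\rho(0)e^{i\xi_1(0)(a-b)}+O(\ell D)$. Integrating $B[z]$ along the segment from $(a-b,0)$ to $(a,b)$ gives $z(a)\ov{z(b)}=f(a-b)+O(\ell D)$.
\end{proof}

\subsection{The contribution of high frequencies}
Set
$$H_L=P_{L/8}\big(F(u_{2L})-F(u_L)\big).$$

\begin{lem}\label{far}
For all $x,y\in\R$,
$$|H_L(x)|\les\alpha_L(x)^{p-2}\beta_L(x),\qquad |H_L(x)|\,|u_{L/32}(y)|\les\Lambda_L\,\beta_L(x)\,\beta_L(x,y).$$
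\end{lem}

\begin{proof}
By \eqref{Lambda} it is enough to prove this with $\alpha_L(x)^\kappa$ in place of $\Lambda_L$. After a dilation we can then assume that $L=1$, and we drop the indices. Let $z=u_{64}$, $z^\sharp=(1-P_{1/8})z$ and
$$\nu(x)=\sup_a\ja{a}^{-n-1}|z^\sharp(x+a)|\les\alpha(x).$$
The spectra of $z^\sharp$ and $u_{1/32}$ are at distance at least $1/16$. Hence $z^\sharp(x)\ov{u_{1/32}(y)}$ is the convolution of $B[z]$ with a Schwartz function, and $\nu(x)|u_{1/32}(y)|\les\beta(x,y)$. Both claims thus follow from
\begin{equation}\label{far1}
|H(x)|\les\alpha(x)^\kappa\beta(x)\nu(x).
\end{equation}
We prove \eqref{far1} at $x=0$, where $\alpha,\beta,\nu,\xi$ are now evaluated. We write $f=\cO(X)$ if $|f(a)|\les\ja{a}^CX$ for all $a$; this property is preserved by convolution with a Schwartz function. We have $u_1,u_2=\cO(\alpha)$ and $v:=u_2-u_1=(P_2-P_1)z^\sharp=\cO(\nu)$, so that $|H(0)|\les\alpha^{p-1}\nu$. This gives \eqref{far1} if $|z(0)|^2\leq C_1\beta$, where $C_1$ is a large constant. Otherwise $|z(0)|$ is comparable to $\alpha$, and by Lemma~\ref{plane}
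$$z(a)=z(0)e^{i\xi a}+\cO(\beta/\alpha).$$

$\bullet$ Case $|\xi|\geq1/4$. Then $P_{1/8}e^{i\xi a}=0$. Thus $\nu\geq|z^\sharp(0)|\gtrsim\alpha$ if $C_1$ is large enough. For $j=1,2$ we have $F(u_j)=c_je^{i\xi a}+\cO(\alpha^{p-2}\beta)$ for some constants $c_j$, and therefore $|H(0)|\les\alpha^{p-2}\beta\les\alpha^\kappa\beta\nu$.

$\bullet$ Case $|\xi|<1/4$. Then $u_1$ and $u_2$ are both equal to $z(0)e^{i\xi a}+\cO(\beta/\alpha)$. Since $F$ is $C^2$, there are constants $c_1,c_2$ such that
$$F(u_2)-F(u_1)=c_1v+c_2e^{2i\xi a}\ov v+\cO(\alpha^\kappa\beta\nu).$$
The first two terms have no spectrum in $(-\frac12,\frac12)$, so they are annihilated by $P_{1/8}$.
\end{proof}

\subsection{The sources of mass and momentum}
Let $w=u_K$ and $\mathcal N=P_KF(u)$, and define
\begin{align*}
\rho^0&=|w|^2,& S^0&=2\Im(\ov w\,\mathcal N),& g_0(\xi)&=m(\xi)^2,\\
\rho^1&=K^{-1}\Im(\ov ww'),& S^1&=K^{-1}\Re(\ov{\mathcal N}w'-\ov w\,\mathcal N'),& g_1(\xi)&=\xi\,m(\xi)^2 .
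\end{align*}
The equation \eqref{eq} gives
\begin{equation}\label{laws}
\partial_t\rho^0+2K\partial_x\rho^1=\fa S^0,\qquad \partial_t\rho^1+K^{-1}\partial_x\big(2|w'|^2-\tfrac12\partial_x^2\rho^0\big)=\fa S^1 .
\end{equation}
For $R\in[1/K,+\infty]$, the errors will be measured by the density
\begin{multline}\label{defe}
e_K(x)=\Lambda_K\beta_K(x)^2+\Lambda_K\int_{|h|\leq8R}K\ja{Kh}^{-1-\frac\kappa2}\beta_K(x,x+h)^2dh\\
+\sum_{L\geq64K}\Lambda_L\iint\omega_K(a)\omega_K(b)\big(\beta_L(x+a)^2+\beta_L(x+a,x+b)^2\big)dadb .
\end{multline}

\begin{prop}\label{source}
Let $Q$ be an open interval with $|Q|\leq8R$. Let $\theta\in C^1(\R;\R)$ be bounded, with bounded derivative, and vanish outside $Q$. Then for $k=0,1$ and all $\Theta\geq\|\theta\|_{L^\infty}$, with $z=u_{64K}$ and $c_p=\frac{p-1}{p+1}$,
$$\Big|\int\theta S^k-\frac{c_p}K\int\theta'|z|^{p+1}g_k'(\xi_K)\Big|\les\Theta\int_Qe_K+\frac{\Lambda_K}{\Theta K^2}\int(\theta')^2\alpha_K^4 .$$
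\end{prop}

\begin{proof}
\underline{Step 1: high frequencies.} We have $\mathcal N=P_KF(z)+\sum_{L\geq64K}P_KH_L$, and $w=P_Ku_{L/32}$ for $L\geq64K$. The contribution of $H_L$ to $S^k(x)$ is therefore
$$\les\iint\omega_K(a)\omega_K(b)\,|H_L(x+a)|\,|u_{L/32}(x+b)|\,dadb ,$$
and by Lemma~\ref{far} the sum over $L$ is $\les e_K(x)$. It remains to treat the contribution $S^k_0$ of $P_KF(z)$. We dilate the space variable so that the frequency $K$ becomes $1$, and we drop the indices. After this dilation $\|z\|_{L^2}^2\leq K$, and the number $\Lambda=\Lambda_K$ is left as it is. Set $\rho=|z|^2$, $\sigma=\frac{p-1}2$, $V=\rho^\sigma$ and
$$Z^2=\int_Q\beta(x)^2dx+\iint_{Q\times Q}\ja{x-y}^{-1-\frac\kappa2}\beta(x,y)^2dxdy .$$
Since $\Lambda Z^2\leq\int_Qe$, it is enough to prove
\begin{equation}\label{near}
\Big|\int\theta S_0^k-c_p\int\theta'\rho^{\sigma+1}g_k'(\xi)\Big|\les\Lambda Z\big(\Theta Z+\|\theta'\alpha^2\|_{L^2}\big).
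\end{equation}

\underline{Step 2: plane wave approximation.} There is a Schwartz function $\Gamma_k$ on $\R^2$, independent of $z$, such that
$$\rho^k(x)=\iint\Gamma_k(a,b)z(x+a)\ov{z(x+b)}\,dadb,\qquad \iint\Gamma_k(a,b)e^{i\xi(a-b)}dadb=g_k(\xi).$$
As $S_0^k$ is the derivative of $\rho^k$ with respect to $z$ in the direction $-iVz$, we get
$$S^k_0(x)=-i\iint\!\!\int_0^1(a-b)\,\Gamma_k(a,b)\,V'(y)\,z(x+a)\ov{z(x+b)}\,d\tau dadb,$$
where $y=x+b+\tau(a-b)$. In $\int\theta S_0^k$, we replace $z(x+a)\ov{z(x+b)}$ by $\rho(y)e^{i\xi(y)(a-b)}$, and then $\theta(x)$ by $\theta(y)$. We have $|V'|\les\Lambda\beta$. By Lemma~\ref{plane} and \eqref{slow}, the two errors are respectively $\les\Lambda\int|\theta|\beta^2$ and $\les\Lambda\int|\theta'|\alpha^2\beta$, which is acceptable for \eqref{near}. Taking $y$ as the variable of integration, we are left with
$$-\int\theta\,V'\rho\,f=-c_p\int\theta\,(\rho^{\sigma+1})'f,\qquad f:=g_k'(\xi(\cdot)).$$

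\underline{Step 3: integration by parts on the level sets.} Write
$$\rho^{\sigma+1}=\sum_{r<\|z\|_{L^\infty}^2}\Pi_r,\qquad \Pi_r=\min(\rho,2r)^{\sigma+1}-\min(\rho,r)^{\sigma+1}.$$
To obtain \eqref{near} we have to bound $\sum_r|\int(\theta\Pi_r)'f|$. We have $|\Pi_r'|\les r^\sigma\beta$ and $0\leq\Pi_r\les r^\sigma\rho$, hence
\begin{equation}\label{lc1}
\|(\theta\Pi_r)'\|_{L^2}\les r^\sigma\big(\Theta Z+\|\theta'\alpha^2\|_{L^2}\big).
\end{equation}
The Lipschitz function $\theta\Pi_r$ vanishes outside the open set $Q\cap\{\rho>r\}$. On each component $O$ of this set we may therefore subtract from $f$ its mean $f_O$. For $x,y\in O$,
$$|B[z](x,y)|=|z(x)z(y)|\,\Big|\frac{z'(x)}{z(x)}+\frac{\ov{z'(y)}}{\ov{z(y)}}\Big|\geq r|\xi(x)-\xi(y)|\gtrsim r|f(x)-f(y)|,$$
so that
$$\int_O|f-f_O|^2\les\frac1{r^2|O|}\iint_{O\times O}\beta(x,y)^2dxdy.$$
If $|O|\leq1$ we use $\beta(x,y)\les\beta(x)$. Otherwise we use $|O|\leq K/r$, which gives $|O|^{-1}\les(K/r)^{\kappa/2}\ja{x-y}^{-1-\kappa/2}$ on $O\times O$. Since $r\les K$, we obtain
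\begin{equation}\label{lc2}
\sum_O\int_O|f-f_O|^2\les r^{-2}(K/r)^{\kappa/2}Z^2 .
\end{equation}
Finally $\sigma-1=\kappa/2$, so that $\sum_rr^{\sigma-1}(K/r)^{\kappa/4}\les K^{\kappa/4}\|z\|_{L^\infty}^{\kappa/2}\leq\Lambda$. The estimate \eqref{near} follows from \eqref{lc1}, \eqref{lc2} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Morawetz estimates and local decay}\label{sec5}

\subsection{The localised estimates}
Let $R\in[1/K,+\infty]$ and $Q=(x_0-4R,x_0+4R)$. Let $0\leq\chi\leq1$ be a cut-off at the scale $R$, equal to $1$ for $|x-x_0|\leq2R$ and supported in $|x-x_0|<3R$. If $R=+\infty$, then $Q=\R$ and $\chi=1$. We set
$$\mu=\sup_{t\in J}\int_Q\alpha_K^2,\qquad e_{K,h}(x)=e_K(x)+\Lambda_K\beta_K(x,x+h)^2 .$$

\begin{lem}\label{mor}
For all $t,t'\in J$ and $|h|\leq R$,
\begin{gather}
\Big|\int\chi\big(|u_K(t)|^2-|u_K(t')|^2\big)\Big|\les\int_J\int_Q\Big(e_K+\frac{K+\Lambda_K\mu}R\,\alpha_K^2\Big),\label{mass}\\
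\frac1K\int_J\int\chi^2\big|B[u_K](x,x+h)\big|^2\les\mu^2\Big(1+|J|\,\frac{K+\Lambda_K\mu}R\Big)+\mu\int_J\int_Qe_{K,h}.\label{morawetz}
\end{gather}
\end{lem}

\begin{proof}
We drop the index $K$ in $\alpha,\beta,\xi,\Lambda$. By \eqref{Lambda} and \eqref{GN}, $\alpha^{p+1}\les\Lambda\alpha^4\les\Lambda K\mu\alpha^2$ on $Q$. Thus \eqref{mass} follows from \eqref{laws} and from Proposition~\ref{source} with $\theta=\chi$ and $\Theta=1$.

For \eqref{morawetz}, we write $\wt f=f(\cdot+h)$ and we consider
$$\mathcal M(t)=\iint_{x>y}\chi(x)\chi(y)\big(\rho^1(x)\wt\rho^{\,0}(y)-\rho^0(x)\wt\rho^{\,1}(y)\big)dxdy=O(\mu^2).$$
We differentiate $\mathcal M$ using \eqref{laws}. We have the identity
$$|B[w](x,x+h)|^2=|w'|^2\wt\rho^{\,0}+\rho^0|\wt w'|^2-2K^2\rho^1\wt\rho^{\,1}+\tfrac12\partial_x\rho^0\,\partial_x\wt\rho^{\,0}.$$
After integration by parts, the contribution of the fluxes is therefore
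$$\frac2K\int\chi^2|B[w](x,x+h)|^2dx+O(K\mu^2/R),$$
where the remainder collects the terms in which $\chi$ is differentiated. It remains to show that the contribution of the sources is at least $-C\mathcal E$, where
$$\mathcal E=\mu\int_Qe_{K,h}+\Lambda\mu^3/R .$$
The sources in the variable $x$ contribute $\fa\int(\theta_1S^1+\theta_0S^0)$, with
$$\theta_1(x)=\chi(x)\int_{-\infty}^x\chi\wt\rho^{\,0},\qquad \theta_0(x)=-\chi(x)\int_{-\infty}^x\chi\wt\rho^{\,1}.$$
We have $|\theta_k|\les\mu$ and $|\theta_k'|\les\chi^2\wt\alpha^2+\mu/R$. We apply Proposition~\ref{source} with $\Theta=C\mu$. By \eqref{GN},
\begin{equation}\label{L8}
\frac\Lambda{\mu K^2}\int_Q\Big(\alpha^8+\frac{\mu^2}{R^2}\alpha^4\Big)+\frac\mu{KR}\int_Q\alpha^{p+1}\les\mathcal E .
\end{equation}
This controls the errors in Proposition~\ref{source}, and also the part of the main terms which contains $\chi'$. Since $g_1'=m^2+\xi g_0'$, we obtain
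$$\int(\theta_1S^1+\theta_0S^0)=\frac{c_p}K\int\chi^2|z|^{p+1}\Big(m(\xi)^2\wt\rho^{\,0}+g_0'(\xi)\big(\xi\wt\rho^{\,0}-\wt\rho^{\,1}\big)\Big)+O(\mathcal E).$$
The term containing $m(\xi)^2$ is nonnegative, and so is $\fa$: here we use the defocusing sign. For the other one we observe that
$$|z|^2\big(\xi\wt\rho^{\,0}-\wt\rho^{\,1}\big)=K^{-1}\Im\Big(\ov z\,\wt w\,\big(z'\ov{\wt w}+z\ov{\wt w'}\big)\Big).$$
The function $z'(x)\ov{w(y)}+z(x)\ov{w'(y)}$ is obtained by applying $P_K$ to $B[z]$ in the variable $y$, so it is $O(K\beta(x,y))$. This term is thus $\les K^{-1}\Lambda\int\chi^2\alpha^3\wt\alpha\,\beta(x,x+h)$, which is $\les\mathcal E$ by the Cauchy--Schwarz inequality and \eqref{L8}.

The sources in the variable $y$ are tested against $-\chi(y)\int_y^\infty\chi\rho^0$ for $\wt S^1$ and $\chi(y)\int_y^\infty\chi\rho^1$ for $\wt S^0$. They give the same expressions, with the roles of $x$ and $x+h$ exchanged.
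\end{proof}

\subsection{Global bounds}
Set
$$Y_K^2=K^{-2}\sup_{h\in\R}\int_I\int_\R|B[u_K](x,x+h)|^2dxdt .$$

\begin{prop}\label{global}
We have $Y_K^2\les K^{-1}+K^{-2}$ for all $K$. Moreover, for $K\geq1$ and $t,t'\in I$,
\begin{gather}
\|u_K\|_{L^8(I\times\R)}^8+\|u_K\|_{L^6(I;L^\infty)}^6\les K,\label{L6}\\
\big|\|u_K(t)\|_{L^2}^2-\|u_K(t')\|_{L^2}^2\big|\les K^{\frac\kappa2-1},\label{tight}\\
\|u_K(t)-u_K(t')\|_{L^\infty}\leq C_K|t-t'|^{1/4}.\label{holder}
\end{gather}
\end{prop}

\begin{proof}
By \eqref{peetre}, for all $a,b\in\R$,
\begin{equation}\label{betaY}
\int_I\int_\R\beta_L(x+a,x+b)^2dxdt\les Y_{64L}^2 .
\end{equation}
We apply \eqref{morawetz} with $J=I$ and $R=+\infty$. Since $\mu\les1$ and $\Lambda_L\les L^{\kappa/2}$,
$$KY_K^2\les1+\sum_{L\geq K}L^{\kappa/2}Y_{64L}^2 .$$
The number $\mathcal Y=\sup_{K\geq K_0}KY_K^2$ is finite because $u\in C(I;H^1)$, and we have shown that $\mathcal Y\leq C+CK_0^{\kappa/2-1}\mathcal Y$. As $\kappa<2$, we get $\mathcal Y\les1$ if $K_0$ is a large constant. For $K<K_0$ we write $B[u_K]=(P_K\otimes P_K)B[u_{K_0}]$, which gives $K^2Y_K^2\les1$.

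The choice $h=0$ gives $\|\partial_x|u_K|^2\|_{L^2(I\times\R)}^2\les K$ for $K\geq1$. Then \eqref{L6} follows from the inequalities $\|f\|_{L^4}^4\les\|f\|_{L^1}^2\|f'\|_{L^2}^2$ and $\|f\|_{L^\infty}^3\les\|f\|_{L^1}\|f'\|_{L^2}^2$. The bound \eqref{tight} follows from \eqref{mass} and \eqref{betaY}. Finally $\|\partial_tu_K\|_{L^\infty}\leq C_K(1+\|u\|_{L^\infty}^{p-2})$ with $p-2<3$, and the $L^4L^\infty$ bound in \eqref{stri} gives \eqref{holder} (which is trivial for $|t-t'|\geq1$).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
By \eqref{scaling} we may assume $\|U_0\|_{L^2}\leq1$. Proposition~\ref{global} applies with $\fa=1$ to $H^1$ solutions of \eqref{NLS}. By density, \eqref{L6}--\eqref{holder} hold for $U(s)=\Psi(s)U_0$ on $[0,+\infty)$. By \eqref{L6} and \eqref{holder}, $\|P_KU(s)\|_{L^\infty}\to0$ for each $K\geq1$. By \eqref{tight} and the inequality $(1-m)^2\leq1-m^2$,
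$$\sup_{s\geq0}\|(1-P_K)U(s)\|_{L^2}^2\leq\|U_0\|_{L^2}^2-\|P_KU_0\|_{L^2}^2+CK^{\frac\kappa2-1},$$
which tends to $0$ when $K\to+\infty$. This proves the decay. If $\pi$ is an invariant probability measure, dominated convergence gives $\int\min(1,\|U\|_{L^2(a,a+1)})d\pi(U)=0$ for all $a$, so $\pi=\delta_0$.
\end{proof}

\section{The one-dimensional case}\label{sec6}

We now prove Proposition~\ref{main} for $d=1$. Define $\gamma$, $A$ and $S$ by
\begin{equation}\label{param}
\gamma=\frac\kappa{12},\qquad A^{2+\frac{40}\kappa}=T^{\gamma/2},\qquad S=TA^{-40/\kappa}.
\end{equation}
Let $K_*\in2^{\mathbb Z}$ be such that $1\leq K_*T^{\frac12-\gamma}<2$, and let $R_K=KS$. For $K\geq K_*$ we have $KR_K\geq T^\gamma$, so that by the choice of $n$
\begin{equation}\label{tail}
\int_{|a|>R_K}\omega_L(a)da\les T^{-10},\qquad L\geq K\geq K_* .
\end{equation}
We say that an interval $J\subset I$ is {\em quiet} if
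$$|J|\leq S\qquad\text{and}\qquad\|u_{128}\|_{L^\infty(J\times\R)}\leq A^{-4/\kappa}.$$
On such an interval
\begin{equation}\label{small}
\Lambda_L\les A^{-2}L^{\kappa/4},\qquad L\leq1 .
\end{equation}

\subsection{The exceptional set}
The bound $Y_K\les K^{-1}$ is too weak for small $K$. We now improve it outside a small set. Fix a quiet interval $J$ and define
\begin{gather*}
\mu_K(x)=\sup_{t\in J}\int_{|y-x|<4R_K}\alpha_K(t,y)^2dy,\\
G_K=\big\{x\in\supp\psi_T:\ \mu_L(x)\leq AL\ \text{ for all }L\geq K\big\},\qquad \Omega_K=G_K+[-R_K,R_K].
\end{gather*}
The sets $G_K$ increase with $K$.

\begin{prop}\label{stop}
We have $|\supp\psi_T\setminus G_{K_*}|\les SA^{-1}\log T$, and
$$\|\beta_L\|_{L^2(J\times\Omega_{K_*})}\les A,\qquad L\geq K_* .$$
\end{prop}

\begin{proof}
We show by downward induction on $K\geq K_*$ that $X_K\leq A$, where
$$X_K^2=K^{-2}\sup_{|h|\leq R_K}\int_J\int_{\Omega_K}|B[u_K](x,x+h)|^2dxdt .$$
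For $K\geq1/64$ this holds by Proposition~\ref{global}, and moreover $G_K=\supp\psi_T$, since $A$ is large. Let now $K_*\leq K<1/64$, and assume that $X_L\leq A$ for all $L>K$.

\underline{Step 1: the errors.} For $K'\geq K$, let $W_{K'}=G_{2K'}+[-4R_{K'},4R_{K'}]$. If $L\geq K'$ and $|a|,|b|\leq8R_{K'}$, then
\begin{equation}\label{betaX}
\int_J\int_{W_{K'}}\beta_L(x+a,x+b)^2\les X_{64L}^2+T^{-10}Y_{64L}^2\les A^2 .
\end{equation}
Indeed, we use \eqref{peetre}. The translations smaller than $R_{K'}$ are controlled by $X_{64L}$, because $R_{64L}\geq64R_{K'}$. The other ones are controlled by \eqref{tail}, and $Y_{64L}^2\les T$.

Consider now $e_{K',h}$, defined with some $R\leq R_{K'}$, for $|h|\leq R_{K'}$. In \eqref{defe}, we bound the terms of frequency $L\leq1$ by \eqref{small} and \eqref{betaX}, the large translations being again negligible by \eqref{tail} and \eqref{betaY}. For $L>1$ we use \eqref{Lambda}, \eqref{betaY} and Proposition~\ref{global}. This gives
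\begin{equation}\label{err}
\int_J\int_{W_{K'}}e_{K',h}\les\sum_{L\leq1}L^{\kappa/4}+\sum_{L>1}L^{\frac\kappa2-1}\les1 .
\end{equation}

\underline{Step 2: the local masses.} We claim that for any $R_K$-separated family $(x_i)$ in $G_{2K}$,
\begin{equation}\label{pack}
\sum_i\mu_K(x_i)\les1 .
\end{equation}
Let $K'=64K\leq1$. There are $O(T)$ points, and by \eqref{peetre} and \eqref{tail},
$$\mu_K(x_i)\les\sup_{t\in J}\int_{|x-x_i|\leq5R_K}|u_{K'}|^2+T^{-10}.$$
We apply \eqref{mass} at the frequency $K'$, with $x_0=x_i$, $R=3R_K$, and the same $t'$ for all $i$. Since $x_i\in G_{K'}$, the corresponding $\mu$ is at most $AK'$, so that $\Lambda_{K'}\mu\les K'$ by \eqref{small}. The intervals $Q$ have bounded overlap and lie in $W_{K'}$. Hence
$$\sum_i\mu_K(x_i)\les1+\int_J\int_{W_{K'}}e_{K'}+\frac1S\int_J\int_\R\alpha_{K'}^2,$$
and \eqref{pack} follows from \eqref{err}.

\underline{Step 3: conclusion.} Let $(x_i)$ be a maximal $R_K$-separated family in $G_K$. The intervals $|x-x_i|\leq2R_K$ cover $\Omega_K$. We apply \eqref{morawetz} with $x_0=x_i$ and $R=R_K$, so that $\mu=\mu_K(x_i)\leq AK$ and $\Lambda_K\mu\les K$. By \eqref{err} and \eqref{pack},
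$$X_K^2\les A\sup_{|h|\leq R_K}\Big(\sum_i\mu_K(x_i)+\int_J\int_{W_K}e_{K,h}\Big)\les A .$$
The constant does not depend on $K$, so $X_K\leq A$ for $T$ large. This closes the induction, and the bound on $\beta_L$ is \eqref{betaX} with $K'=K_*$.

On $G_{2K}\setminus G_K$ we have $\mu_K>AK$. By \eqref{pack}, an $R_K$-separated subset of this set has $O(1/(AK))$ elements. Thus $|G_{2K}\setminus G_K|\les R_K/(AK)=S/A$, and there are $O(\log T)$ values of $K$.
\end{proof}

\subsection{Proof of Proposition~\ref{main} for \texorpdfstring{$d=1$}{d=1}}
Let $\lambda=A^{-4/\kappa}$. By \eqref{holder}, an interval $[k,k+1]\subset I$, $k\in\mathbb N$, which is not quiet contributes $\gtrsim\lambda^{10}$ to $\|u_{128}\|^6_{L^6(I;L^\infty)}$. By \eqref{L6}, the number of these intervals is $\les\lambda^{-10}=T/S$. The rest of $I$ is the union of $O(T/S)$ quiet intervals. Let $G$ be the intersection of the corresponding sets $G_{K_*}$ (and $G=\supp\psi_T$ if there is none). By Proposition~\ref{stop},
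$$|\supp\psi_T\setminus G|\les TA^{-1}\log T.$$
In \eqref{cut} we take $R=R_{K_*}\geq T^{(1+\gamma)/2}$, and $\zeta$ equal to $1$ on $G$ and supported in $G+[-R,R]$. The first two terms in \eqref{cut} are then $\les(A^{-1}\log T)^{1/2}+T^{-\gamma}$. By \eqref{trivial}, each unit interval which is not quiet contributes $O(T^{-1/2})$ to the third term. Since $A^2T/S=T^{\gamma/2}$, it remains to show that on each of our quiet intervals
\begin{equation}\label{last}
\int_J\Big|\int F(u)\phi\,dx\Big|dt\les A^2T^{-\gamma}.
\end{equation}
Recall that $|\phi|\les T^{-1/2}$ and $\supp\phi\subset\Omega_{K_*}$. We write
$$F(u)=F(u_{K_*})+\sum_{L\geq K_*}H_L+\sum_{L\geq K_*}(1-P_{L/8})\big(F(u_{2L})-F(u_L)\big).$$

$\bullet$ The first term. By \eqref{GN}, $|u_{K_*}|^2\les AK_*^2$ on $J\times\Omega_{K_*}$. Its contribution to \eqref{last} is
$$\les T^{1/2}(AK_*^2)^{\frac{1+\kappa}2}\les A^{3/2}T^{3\gamma-\frac\kappa2}=A^{3/2}T^{-3\gamma}.$$

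$\bullet$ The last sum. We have $\|F(u_{2L})-F(u_L)\|_{L^1(J\times\R)}\les T$ by \eqref{stri}, and $\|(1-P_{L/8})\phi\|_{L^\infty}\leq C_k(LR)^{-k}$ for all $k$. Since $K_*R\geq T^\gamma$, this contribution is $O(T^{-1})$.

$\bullet$ The terms $H_L$. Let $q=2(p-2)=2+2\kappa\in(2,6)$. By Lemma~\ref{far},
$$\int_J\int|H_L\phi|\les T^{-1/2}\,\|\beta_L\|_{L^2(J\times\Omega_{K_*})}\,\|u_{64L}\|_{L^q(J\times\R)}^{q/2}.$$
If $L\leq T^{1/2}$, then $\|u_{64L}\|_{L^8(J\times\R)}^8\les T^{1/2}$ by \eqref{L6}, and $\|u_{64L}\|_{L^2(J\times\R)}^2\leq T$. By the H\"older inequality $\|u_{64L}\|_{L^q}^q\les T^{1-\kappa/6}$. By Proposition~\ref{stop}, these frequencies contribute $O(AT^{-\gamma}\log T)$. If $L>T^{1/2}$, then $\|\beta_L\|_{L^2}\les L^{-1/2}$ by \eqref{betaY}, and $\|u_{64L}\|_{L^q}^q\les T$ by \eqref{stri}. These frequencies contribute $O(T^{-1/4})$.

This proves \eqref{last}, and completes the proofs of Proposition~\ref{main} and Theorem~\ref{thm1}.\qed

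\section{Scattering: proof of Theorem~\ref{thm2}}\label{sec7}

We write $\fS=\fS^+$ and $\Phi(s)=e^{-is\Delta}\Psi(s)$. For fixed $s$, the map $\Phi(s)$ is weakly sequentially continuous on $L^2$ (Lemma~\ref{weak}). Since \eqref{rate} is uniform on bounded sets, we deduce that if $U_0^n\rightharpoonup U_0$ in $X$ and $s_n\to+\infty$, then
\begin{equation}\label{key}
\fS U_0^n\rightharpoonup\fS U_0\qquad\text{and}\qquad\Phi(s_n)U_0^n\rightharpoonup\fS U_0\qquad\text{in }X.
\end{equation}
When $X=H^1$, we have used here that these sequences are bounded in $H^1$ by conservation of the energy. Set
$$\mathcal H(U)=\begin{cases}\|U\|_{L^2}^2&\text{if }X=L^2,\\[3pt] \|U\|_{H^1}^2+\frac2{p+1}\|U\|_{L^{p+1}}^{p+1}&\text{if }X=H^1.\end{cases}$$
This functional is conserved by the flow, and it is continuous and weakly lower semicontinuous on $X$. By dispersion, $\mathcal H(e^{is\Delta}W)\to\|W\|_X^2$ for all $W\in X$. We define the defect
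$$\mathcal D(U_0)=\mathcal H(U_0)-\|\fS U_0\|_X^2 .$$
We have $\|\Phi(s)U_0\|_X^2\leq\mathcal H(U_0)$ and $\Phi(s)U_0\rightharpoonup\fS U_0$. Hence $\mathcal D\geq0$, and the convergence is strong if $\mathcal D(U_0)=0$. Conversely, if $U_0\in\mathbf S^+(X)$, then $\mathcal H(U_0)=\lim\mathcal H(e^{is\Delta}\fS U_0)=\|\fS U_0\|_X^2$. Therefore
$$\mathbf S^+(X)=\{U_0\in X:\ \mathcal D(U_0)=0\}.$$

$(i)$ By \eqref{key}, $\mathcal D$ is upper semicontinuous on $X$. So $\mathbf S^+(X)=\bigcap_k\{\mathcal D<1/k\}$ is a $G_\delta$ set, and so is $\mathbf S^-(X)$. Their intersection is dense by \eqref{known}.

$(ii)$ Let $U_0\in\mathbf S^+(X)$, $U_0^n\to U_0$ in $X$, and $s_n\to+\infty$. Then $\Phi(s_n)U_0^n\rightharpoonup\fS U_0$ by \eqref{key}, and
$$\limsup_n\|\Phi(s_n)U_0^n\|_X^2\leq\mathcal H(U_0)=\|\fS U_0\|_X^2.$$
The convergence is thus strong, and $\|\Psi(s_n)U_0^n-\Psi(s_n)U_0\|_X\to0$. Together with the continuity of the flow on bounded time intervals, this is the stability. Conversely, assume that $U_0$ is stable, and choose $U_0^n\in\Sigma$ converging to $U_0$ in $X$. Then $\Phi(s)U_0^n\to\Phi(s)U_0$ in $X$, uniformly in $s\geq0$. By \eqref{known}, each $\Phi(s)U_0^n$ has a strong limit when $s\to+\infty$, and hence so has $\Phi(s)U_0$.

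$(iii)$ The continuity follows from $(ii)$. Let $W\in X$ and set $U_0^n=\Psi(-n)e^{in\Delta}W$. Then $\Phi(n)U_0^n=W$ and $\mathcal H(U_0^n)\to\|W\|_X^2$. Let $U_0$ be the weak limit in $X$ of a subsequence. By \eqref{key} we have $\fS U_0=W$, and by lower semicontinuity $\mathcal H(U_0)\leq\|W\|_X^2$. Thus $\mathcal D(U_0)=0$, that is $U_0\in\mathbf S^+(X)$.\qed

\appendix

\section{Weak continuity of the flow}

The following fact is standard.

\begin{lem}\label{weak}
If $U_0^n\rightharpoonup U_0$ in $L^2(\R^d)$, then $\Psi(s)U_0^n\rightharpoonup\Psi(s)U_0$ for all $s\in\R$.
\end{lem}

\begin{proof}
We work on a compact time interval containing $0$ and $s$. Let $q=\frac{4(p+1)}{d(p-1)}>p+1$, so that $(q,p+1)$ is an admissible pair. The solutions $U^n=\Psi(\cdot)U_0^n$ are bounded in $L^\infty L^2\cap L^qL^{p+1}$. Hence $F(U^n)$ is bounded in $L^{q'}L^{(p+1)'}$, and $\partial_sU^n$ is bounded in $L^{q'}H^{-2}$. By the local smoothing estimate \cite{CS}, the dual Strichartz estimate and the Christ--Kiselev lemma \cite{CK} (note that $q'<2$), $U^n$ is bounded in $L^2H^{1/2}_{loc}$. By the Aubin--Lions and Ascoli theorems, any subsequence has a further subsequence which converges in $L^2_{loc}$ in space-time, and weakly in $L^2$ at each time. The limit belongs to $L^\infty L^2\cap L^qL^{p+1}$ and solves \eqref{NLS} with data $U_0$. It is equal to $\Psi(\cdot)U_0$ by uniqueness in this class \cite{Tsutsumi,Cazenave}.
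\end{proof}

\end{document}
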